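\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sing}{Sing}

\title{On birational rigidity of Fano hypersurfaces of arbitrary index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an arithmetic condition that is necessary and sufficient for birational rigidity of a quasi-smooth terminal Fano hypersurface of any index, provided that its dimension is large compared with its weights. For threefolds the condition says that the index is one. We also prove that the largest index $I(n)$ of a birationally rigid $n$-fold hypersurface satisfies $\log_2\log_2I(n)=n+O(1)$.
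\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

A Mori fibre space over a point is a $\QQ$-factorial terminal Fano variety of Picard rank one. It is \emph{birationally rigid} if every Mori fibre space birational to it is isomorphic to it, and \emph{birationally superrigid} if moreover all its birational self-maps are biregular. We study these properties for complex weighted hypersurfaces.

By a \emph{Fano hypersurface} we mean a well-formed quasi-smooth hypersurface
$$
X=\{f=0\}\subset\PP(a_0,\ldots,a_{n+1}),\qquad a_0\leqslant a_1\leqslant\cdots\leqslant a_{n+1}=a,
$$
of dimension $n\geqslant3$ and degree $d>a$, with terminal singularities, such that $\iota=\sum a_i-d$ is positive. The group $\Cl(X)\cong\ZZ$ is generated by the class $H$ of $\mathcal{O}_X(1)$, and $-K_X\sim\iota H$. Thus $\iota$ is the Fano index. In dimension three it decides rigidity.

\begin{theorem}[{\cite{CPR,CP,ACP}}]
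\label{theorem:ACP}
A three-dimensional Fano hypersurface is birationally rigid exactly when $\iota=1$.
\end{theorem}

The non-rigidity for $\iota\geqslant2$ is due to Abban (Ahmadinezhad), Cheltsov and Park \cite{ACP}. Their conjecture on the solid members was proved by Okada \cite{Okada-solid}. Further criteria for non-rigidity and non-solidity are in \cite{Prokhorov,CDG}, and \cite{DGO} is a survey. In higher dimensions, superrigidity is known for many varieties of index one; see for instance \cite{Pukhlikov,deFernex,Zhuang,CSZ}. The lack of superrigid examples of larger index was pointed out in \cite[Remark~5.4]{Okada-codim}.

Our aim is to find the condition that takes the place of $\iota=1$ in higher dimensions. Let $T$ be the set of $t\in(0,1)$ such that either at least two of the numbers $ta_i$ are integers, or exactly one is and $td$ is not. Equivalently, $e^{2\pi\sqrt{-1}\,t}$ fixes a non-zero point of the affine cone over $X$. Writing $\{\cdot\}$ for the fractional part, put
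$$
\delta(t)=\sum_{i=0}^{n+1}\{ta_i\}-\{td\}-1 .
$$
Then $\delta(t)\equiv\iota t$ modulo $\ZZ$, and the terminality of $X$ means that $\delta>0$ on~$T$. The condition is the following.
\begin{itemize}
\item[$(*)$] We have $\iota\leqslant a_1$, and for each $t\in T$ at most one index $i$ satisfies $\iota\{ta_i\}>a_i\delta(t)$.
\end{itemize}

\begin{theorem}
\label{theorem:main}
Let $X$ be a Fano hypersurface of dimension $n$.
\begin{enumerate}[(i)]
\item Suppose that $\iota>a_1$, or that there are $t\in T$ and $j$ such that $\iota\{ta_i\}\geqslant a_i\delta(t)$ for all $i\leqslant j$, with strict inequality for at least two of these $i$. Then $X$ is not birationally rigid (see Section~\ref{section:non-rigid}).
\item Suppose that $n\geqslant400a^5$. Then $X$ is birationally rigid if and only if $(*)$ holds, and in this case it is birationally superrigid (see Section~\ref{section:rigid}).
\end{enumerate}
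\end{theorem}

No generality assumption is made on $X$. For each bound on the weights, part (ii) decides rigidity in all but finitely many families.

Condition $(*)$ holds when $\iota=1$, since then $\delta(t)\geqslant t$. All $35$ families of threefolds with $\iota\geqslant2$ satisfy the hypothesis of (i). Hence (i) contains the non-rigidity statement of \cite{ACP}, and Theorem~\ref{theorem:ACP} says that a threefold hypersurface is rigid if and only if $(*)$ holds. This equivalence fails for a fourfold (Example~\ref{example:fourfold}), so the hypothesis on $n$ in (ii) cannot be dropped. We do not claim that our bound is optimal.

If $\Sing(X)$ has codimension at least $2a$, then $\delta\geqslant1$ on $T$, and the second half of $(*)$ follows from the first.

\begin{corollary}
Suppose that $n\geqslant400a^5$ and that $\Sing(X)$ has codimension at least $2a$. Then $X$ is birationally rigid if and only if its index does not exceed its second smallest weight.
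\end{corollary}

Both halves of $(*)$ are needed in general. Let exponents denote repeated weights. The hypersurfaces
$$
X_{6l}\subset\PP(1,2,2,3^{2l-1})\quad\text{and}\quad X_{60l}\subset\PP(1,3,4,5^{12l-1})
$$
both have $\iota=a_1$. For large $l$ the first is superrigid, while the second is not rigid, because of $t=2/5$.

We also determine how large the index can be. Let $I(n)$ be the largest index of a birationally rigid Fano hypersurface of dimension $n$, so that $I(3)=1$. Define Sylvester's sequence by $s_0=2$ and $s_{k+1}=s_0\cdots s_k+1$.

\begin{theorem}
\label{theorem:growth}
For $n\geqslant10$ we have $s_{n-8}\leqslant I(n)<2(s_n-1)^2$, and there is a superrigid Fano hypersurface of dimension $n$ and index $s_{n-8}$. In particular, $\log_2\log_2I(n)=n+O(1)$.
\end{theorem}

This is proved in Section~\ref{section:index}. Several of our tools come from earlier work. Comparing degrees of divisors across a self-link follows Prokhorov \cite{Prokhorov}. Lemma~\ref{lemma:mult} is a weighted form of an estimate of Pukhlikov \cite{Pukhlikov}, and Lemma~\ref{lemma:centre} adapts the counting argument of Zhuang \cite{Zhuang}. Sylvester's sequence was used to construct extremal Fano varieties in \cite{ETW,Wang}.

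\section{Birationally non-rigid Fano hypersurfaces}
\label{section:non-rigid}

Let $C\subset\Aff^{n+2}$ be the affine cone over $X$, and let $R=\bigoplus_mH^0(X,mH)$ be its coordinate ring. The ring $R$ is factorial, and the coordinates $x_i$ are distinct primes in it. By a \emph{cone} we mean a closed subset invariant under the weighted action of $\CC^*$.

Let $E$ be an exceptional prime divisor over $X$, with log discrepancy $A=A(E)>1$. For homogeneous $G\in R$, let $v(G)$ be the coefficient of $E$ in the pull-back of $\{G=0\}$. This defines a $\CC^*$-invariant valuation $v$ on~$C$, which is a rational multiple of a divisorial valuation. Its centre $B$ is the cone over the centre of $E$, and we denote the codimension of $B$ in $C$ by $c\geqslant2$. The log discrepancy of $v$ on $C$ is also $A$, because $C\setminus0$ is \'etale locally the product of $\CC^*$ and a quasi-\'etale cover of an open subset of~$X$.

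Since $v$ is integral on $\CC(X)$ and $K_X+\iota H\sim0$, there is a unique $t\in[0,1)$ such that
\begin{equation}
\label{equation:congruence}
v(G)\equiv t\deg G\quad\text{and}\quad A\equiv\iota t\pmod{\ZZ}.
\end{equation}
If $x_i$ does not vanish on $B$, then $ta_i\in\ZZ$. Hence $t\in T\cup\{0\}$, and the denominator $r$ of $t$ divides a weight. As $rv$ is integral and $C\setminus0$ is smooth,
\begin{equation}
\label{equation:codim}
A\geqslant c/r\geqslant c/a.
\end{equation}

Conversely, let $t\in T$, and let $p\in C\setminus0$ be a corresponding fixed point. Choose $l$ with $\frac{\partial f}{\partial x_l}(p)\neq0$. Then $ta_l\equiv td$ modulo $\ZZ$, and the $x_i$ with $i\neq l$ are \'etale coordinates at $p$. So $1+\delta(t)=\sum_{i\neq l}\{ta_i\}$ is the age that appears in the Reid--Tai criterion \cite{Reid}. If $\delta(t)<1$, the weighted blow up of the quotient singularity with weights $\{ta_i\}$, $i\neq l$, extracts a divisor $E_t$ with
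$$
A(E_t)=1+\delta(t),\qquad v(x_i)\in\{ta_i\}+\ZZ_{\geqslant0}\quad\text{for all }i.
$$

For any $E$ and any homogeneous $G\in R$, put
$$
b(G)=v(G)-\frac{A-1}{\iota}\deg G.
$$
For a mobile linear system $\M\subset|mH|$, let $v(\M)$ and $b(\M)$ be the values on a general member. We call $E$ a \emph{maximal divisor} of $\M$ if $b(\M)>0$, that is, if $(X,\frac{\iota}{m}\M)$ is not canonical at $E$. By the Noether--Fano inequality, $X$ is superrigid if no mobile system has a maximal divisor \cite{Corti}.

\begin{lemma}
\label{lemma:link}
Suppose that $X$ is birationally rigid and that a mobile system $\M$ has a maximal divisor. Then there is a Sarkisov link
$$
X\xleftarrow{\ \varphi\ }Y\dashrightarrow Y'\longrightarrow X'\cong X
$$
that extracts a maximal divisor $E$ of $\M$ and contracts a divisor $\{u=0\}$, where $u\in R$ is prime. We have $b(u)=1$. For every other homogeneous prime $G$, the transform of $\{G=0\}$ on $X'$ has degree
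$$
\deg'G=\deg G-b(G)\deg u>0.
$$
\end{lemma}

\begin{proof}
Take an extremal extraction that computes the canonical threshold of $\M$ and play the two-ray game. This is the construction of \cite{Corti}, which works in every dimension by \cite{BCHM}. By rigidity, the link ends with the contraction of a divisor $E'\neq E$ onto $X'\cong X$.

The order of $\Cl(Y)/\langle E,E'\rangle$ equals both the degree of $E'$ on $X$ and the degree of $E$ on $X'$. So $E$ has degree $\deg u$ on $X'$, while $-K_Y$ has degree~$\iota$. The proper transform of $\{G=0\}$ on $Y$ is $\QQ$-linearly equivalent to
$$
\frac{\deg G}{\iota}(-K_Y)-b(G)E.
$$
This gives the formula. For $G=u$ the degree on $X'$ is zero, so $b(u)=1$.
\end{proof}

\begin{lemma}
\label{lemma:non-rigid}
Suppose that there are an exceptional divisor over $X$ and indices $i<j$ such that $b(x_k)\geqslant0$ for all $k\leqslant j$, and $b(x_i),b(x_j)>0$. Then $X$ is not birationally rigid.
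\end{lemma}

\begin{proof}
Suppose that $X$ is rigid. We first find a link as in Lemma~\ref{lemma:link} whose divisor $E$ satisfies the same inequalities. Let $m$ be divisible by all the weights. Let $\M_1$ be spanned by the $x_k^{m/a_k}$ with $k\leqslant j$, and let $\M_2$ be spanned by those with $k\in\{i,j\}$. If $\M_1$ has a maximal divisor, we apply Lemma~\ref{lemma:link} to $\M_1$.

Otherwise $b(\M_1)\leqslant0$ for every exceptional divisor. The set of maximal divisors of $p\M_1+\M_2$ is non-empty by hypothesis, and it decreases as $p$ grows. For large $p$ the corresponding pair is klt, so this set is finite \cite[Proposition~2.36]{KM}. Hence for $p\gg0$ all its elements have $b(\M_1)=0$ and $b(\M_2)>0$. We then apply Lemma~\ref{lemma:link} to $p\M_1+\M_2$.

One of $x_i,x_j$ differs from $u$. So there is a prime $G\neq u$ with $b(G)>0$ and $\deg'G<a_j$. Choose such a $G$ with $e=\deg'G$ minimal. A prime $P\neq u$ of degree at most $e$ is a polynomial in $x_0,\ldots,x_{j-1}$, so $b(P)\geqslant0$. The minimality of $e$ then gives $b(P)=0$. Since $b(u)=1$, the number $b(F)$ is a non-negative integer for every non-zero $F\in R_e$. Therefore the divisors
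$$
\varphi^*\{F=0\}-\frac{e(A-1)}{\iota}E,\qquad 0\neq F\in R_e,
$$
are integral and effective. Their images on $X'$ form a linear system of degree $e$ and of the same dimension as $|eH|$. This system is complete, because $X'\cong X$. So it contains the transform of $\{G=0\}$, and $G$ divides a non-zero element of $R_e$. This is impossible, since $\deg G>e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}(i)]
Suppose that $\iota>a_1$. Being terminal, $X$ is smooth at the generic point of a component of $\{x_0=x_1=0\}$. The blow up of this point has $A=2$ and $b(x_k)\geqslant1-a_k/\iota>0$ for $k=0,1$. So Lemma~\ref{lemma:non-rigid} applies. Suppose instead that $\iota\leqslant a_1$ and that $t,j$ are as in the statement. A strict inequality with $i\geqslant1$ gives $\delta(t)<1$, and Lemma~\ref{lemma:non-rigid} applies to $E_t$.
\end{proof}

Of the $35$ families in \cite[Table~1]{ACP}, thirty have $\iota>a_1$. The other five satisfy the second hypothesis of (i) with $j=2$, as Table~\ref{table:five} shows.

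\begin{table}[h]\small
\caption{\footnotesize The threefold families with $2\leqslant\iota\leqslant a_1$.}
\label{table:five}
$$
\renewcommand\arraystretch{1.4}
\begin{array}{|c|c|c|c|c|c|}
\hline
\text{No.}&X&\iota&t&(\{ta_i\})_i&\delta(t)\\
\hline\hline
100&X_{18}\subset\PP(1,2,3,5,9)&2&3/5&\frac15(3,1,4,0,2)&1/5\\ \hline
101&X_{22}\subset\PP(1,2,3,7,11)&2&4/7&\frac17(4,1,5,0,2)&1/7\\ \hline
102&X_{26}\subset\PP(1,2,5,7,13)&2&4/7&\frac17(4,1,6,0,3)&1/7\\ \hline
103&X_{38}\subset\PP(2,3,5,11,19)&2&6/11&\frac1{11}(1,7,8,0,4)&1/11\\ \hline
110&X_{21}\subset\PP(1,3,5,7,8)&3&3/8&\frac18(3,1,7,5,0)&1/8\\ \hline
\end{array}
$$
\end{table}

\begin{example}
\label{example:fourfold}
Let $X_{35}\subset\PP(1,2,5,5,7,17)$ be quasi-smooth, for instance given by
$$
x_0^{35}+x_0x_5^2+x_2^7+x_3^7+x_4^5+x_4x_1^{14}=0.
$$
Here $\iota=2$, and $T$ consists of the fractions with denominator $2$, $5$ or $17$. We have $\delta(\frac12)=1$ and $\delta(\frac k5)=\frac25,\frac95,\frac15,\frac85$ for $k=1,2,3,4$. Since $5+5+7=17$, we have $\delta(t)\geqslant\{2t\}>0$ for $t=\frac k{17}$. So $X$ is terminal.

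Let us check $(*)$. If $t<\frac12$, then $2\{ta_i\}\leqslant2ta_i\leqslant a_i\delta(t)$ for all $i$. If $t\geqslant\frac35$ and $i\geqslant1$, then $2\{ta_i\}\leqslant(2t-1)a_i\leqslant a_i\delta(t)$, because $a_i$ is even or at least $5$. The remaining values $\frac12,\frac9{17},\frac{10}{17}$ have $\delta\geqslant1$. Thus $(*)$ holds.

After a linear change of $x_2,x_3$, we may assume that $x_2$ vanishes at one of the seven singular points of index $5$. The divisor $E_{3/5}$ over this point has $v(x_2)\geqslant1$. Hence $b(x_0)>0$, $b(x_1)\geqslant0$ and $b(x_2)>0$. By Lemma~\ref{lemma:non-rigid}, the fourfold $X$ is not birationally rigid.
\end{example}

\section{Birationally superrigid Fano hypersurfaces}
\label{section:rigid}

In this section we prove Theorem~\ref{theorem:main}(ii). We show that the centre of a maximal divisor has small codimension, and then we compare the divisor with a monomial valuation.

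For a set of indices $S$, let $f_S$ be obtained from $f$ by putting $x_i=0$ for $i\in S$, and let $C_S=\{f_S=0\}\subset\Aff^{n+2}$. The partial derivatives of $f$ vanish simultaneously only at the origin. Therefore
\begin{equation}
\label{equation:partials}
\dim\{\partial f/\partial x_l=0\text{ for all }l\notin S\}=|S|,\qquad\dim\Sing(C_S)\leqslant2|S|.
\end{equation}

\begin{lemma}
\label{lemma:mult}
Let $Z\subset C_S$ be an irreducible cone with $\dim Z\geqslant2|S|+4$. Let $G\in\CC[C_S]$ be non-zero and homogeneous of degree $m$. Suppose that $x_0$ does not divide $G$, or that $x_0$ does not vanish on $Z$. Then $\mult_ZG\leqslant m/a_1$.
\end{lemma}

\begin{proof}
Put $\mu=\mult_ZG$. Dividing by a power of $x_0$, we may assume that $x_0$ does not divide $G$. Let $V=C_S\cap\{x_0=0\}\subset\Aff^{n+1}$, and let $Z'$ be a component of $Z\cap V$. Applying \eqref{equation:partials} to $S\cup\{0\}$, we get
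$$
\dim\Sing(V)\leqslant2|S|+1\leqslant\dim Z'-2.
$$
In particular, $V$ is a normal irreducible hypersurface. The function $G|_V$ is non-zero and has multiplicity at least $\mu$ at every point of $Z'\setminus\Sing(V)$.

Let $W$ be the closure in $Z'\times\Aff^{n+1}\times\Aff^1$ of
$$
\{(p,\xi,s):s\neq0,\ p+s\xi\in V\}\cong Z'\times V\times\CC^*,
$$
and put $g=G(p+s\xi)/s^\mu$. On $(Z'\setminus\Sing(V))\times V$, the pull-back of $G$ from the second factor lies in the $\mu$-th power of the ideal of the diagonal. This ideal pulls back into $(s)$. So $g$ is regular on $W$ outside the set where $s=0$ and $p\in\Sing(V)$. That set has codimension at least two in $W$, so $g$ is integral over $\CC[W]$.

Now give $p_i$, $\xi_i$ and $s$ the degrees $a_i$, $a_i-a_1$ and $a_1$, where $1\leqslant i\leqslant n+1$. Then $\CC[W]$ is a non-negatively graded domain, and $g\neq0$ is homogeneous of degree $m-\mu a_1$. Hence $m-\mu a_1\geqslant0$.
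\end{proof}

\begin{lemma}
\label{lemma:lct}
Let $n\geqslant5$, and let $\M\subset|mH|$ be mobile. Outside a cone of dimension at most $3$, the log canonical threshold of the base ideal of $\M$ on $C$ is at least $(a_1+1/a_1)/m$.
\end{lemma}

\begin{proof}
Let $F$ and $G$ be general members of $\M$. At a common zero $p\in C\setminus0$, let $e_1$ be the smaller of their multiplicities, and let $e_2$ be the multiplicity of their intersection cycle. By Lemma~\ref{lemma:mult}, we have $e_1\leqslant m/a_1$ outside a cone of dimension at most $3$.

Suppose that $e_2>m^2$ along an irreducible cone $Z$ of dimension at least~$3$. General forms of degrees $a_0,\ldots,a_{n+1}$ in $n+2$ variables of degree one define a finite map $\psi\colon\Aff^{n+2}\to\Aff^{n+2}$. By generic smoothness, $\psi$ is \'etale over a chosen point of $Z\setminus0$, and $\psi^*f$ defines a smooth hypersurface in $\PP^{n+1}$. On this hypersurface, the complete intersection $\psi^*F=\psi^*G=0$ of type $(m,m)$ has multiplicity at most $m^2$ along every subvariety of dimension at least $2$, by \cite[Proposition~5]{Pukhlikov}. This is a contradiction.

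It remains to consider a point $p$ with $e_1\leqslant m/a_1$ and $e_2\leqslant m^2$. Restrict the ideal $(F,G)$ to a general smooth surface germ through $p$. The threshold does not increase, and the restricted ideal has order $e_1$ and Samuel multiplicity $e_2$. By the inequality of Demailly and Pham \cite{DP}, its threshold is at least
$$
\frac1{e_1}+\frac{e_1}{e_2}\geqslant\frac1{e_1}+\frac{e_1}{m^2}\geqslant\frac{a_1+1/a_1}{m}.
$$
The last step holds because $1/x+x/m^2$ decreases for $0<x\leqslant m$.
\end{proof}

\begin{lemma}
\label{lemma:centre}
Suppose that $n\geqslant400a^5$ and $\iota\leqslant a_1$. Then the codimension $c$ of the centre of a maximal divisor of a mobile system satisfies $n\geqslant3c+3$.
\end{lemma}

\begin{proof}
Let $\M\subset|mH|$ be the system. For $1\leqslant i\leqslant4$, put $\lambda_i=a_1+\frac{i}{5a_1}$, and let $Z_i$ be the non-klt locus of $\frac{\lambda_i}{m}\M$ on $C\setminus0$. It suffices to show that $Z_1$ is empty. Indeed, a maximal divisor then satisfies
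$$
A-1<a_1v(\M)/m<a_1A/\lambda_1.
$$
So $A<5a_1^2+1$, and $c<6a^3$ by \eqref{equation:codim}.

Suppose that $Z_1\neq\varnothing$. By Lemma~\ref{lemma:lct}, the sets $Z_1\subset\cdots\subset Z_4$ have dimensions in $\{1,2,3\}$. Choose $i$ such that $Z_i$ and $Z_{i+1}$ have the same dimension $p$, and let $Z$ be a common component of dimension $p$. Let $J\subset R$ consist of the functions that lie in the multiplier ideal of $\frac{\lambda_{i+1}}m\M$ on $C\setminus0$. We estimate the length $\ell$ of $R/J$ at the generic point of $Z$ in two ways.

\emph{Lower bound.} Put $\kappa=\lambda_{i+1}/\lambda_i-1\geqslant1/(8a^2)$. There is a non-klt place $\nu$ of $\frac{\lambda_i}m\M$ with centre $Z$. It satisfies $\nu(J)>\kappa A(\nu)$, so the log canonical threshold of $J$ along $Z$ is less than $1/\kappa$. The regular local ring $\mathcal{O}_{C,Z}$ has dimension at least $n-2$. As in \cite{dFEM}, we degenerate $J$ in its completion to a monomial ideal of colength $\ell$. The threshold does not increase. So we can give the variables non-negative weights with sum $1$ such that every monomial in this ideal has weight greater than $\kappa$. The $\lfloor\kappa(n-2)\rfloor$ lightest variables have total weight at most $\kappa$. Counting square-free monomials in them, we get
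\begin{equation}
\label{equation:lower}
\log_2\ell\geqslant\lfloor\kappa(n-2)\rfloor\geqslant\frac{n}{8a^2}-2.
\end{equation}

\emph{Upper bound.} Let $\pi\colon\widetilde X\to X$ be a log resolution of $\M$, and let $D$ be the fixed part of $\frac{\lambda_{i+1}}m\pi^*\M$. By the valuative description of multiplier ideals, $J_k$ is the space of sections of
$$
\pi_*\mathcal{O}_{\widetilde X}\big(K_{\widetilde X}+\lceil\pi^*(kH-K_X)-D\rceil\big).
$$
For $k\geqslant a$ we have $k+\iota>\lambda_{i+1}$. By Kawamata--Viehweg vanishing, this sheaf and $\mathcal{O}_X(k)$ then have no higher cohomology. So $\dim(R/J)_k$ is given by a quasi-polynomial for all $k\geqslant a$, and the Hilbert series $h(\tau)$ of $R/J$ is a rational function of degree less than $a$. Its poles are roots of unity of order at most $a$, and they have multiplicity at most $p$. Put
$$
\Phi(\tau)=(1-\tau)\prod_{j=2}^a(1+\tau+\cdots+\tau^{j-1}).
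$$
Then $P=h\Phi^p$ is a polynomial of degree at most $4a^2$. The absolute values of the coefficients of $\Phi$ add up to at most $2\cdot a!$. Hence
$$
\lim_{\tau\to1}(1-\tau)^ph(\tau)=\frac{P(1)}{(a!)^p}\leqslant2^p\sum_{k\leqslant4a^2}\dim R_k\leqslant8(n+3)^{4a^2}.
$$
The limit is at least $\ell/a^p$, because some $p$ coordinates are algebraically independent on $Z$. Thus
\begin{equation}
\label{equation:upper}
\ell\leqslant8a^3(n+3)^{4a^2}.
\end{equation}

Write $n=400a^5x$ with $x\geqslant1$. Then $\log_2(n+3)\leqslant10ax$, so \eqref{equation:upper} gives $\log_2\ell\leqslant43a^3x$. But \eqref{equation:lower} gives $\log_2\ell\geqslant50a^3x-2$, a contradiction.
\end{proof}

For an exceptional divisor $E$ over $X$, put
$$
w_i=v(x_i),\qquad|w|=\sum w_i,\qquad S=\{i:w_i>0\}.
$$
Let $\rho$ be the second largest of the ratios $w_i/a_i$, counted with repetitions.

\begin{lemma}
\label{lemma:key}
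Assume one of the following:
\begin{enumerate}[(a)]
\item $n\geqslant3c+3$;
\item $A=|w|$, the polynomial $f_S$ is irreducible, and $\partial f/\partial x_l$ does not vanish identically on $B$ for some $l\notin S$.
\end{enumerate}
Then $A-|w|$ is a non-negative integer. If $m>0$ and $F\in R_m$ is not divisible by any coordinate, then
$$
\frac{v(F)}{m}\leqslant\rho+\frac{A-|w|}{a_1}.
$$
\end{lemma}

\begin{proof}
In case (a) we have $|S|\leqslant c+1<\dim B$. By \eqref{equation:partials}, some $\partial f/\partial x_l$ with $l\notin S$ does not vanish identically on $B$. Hence $f_S\neq0$ and $|S|\leqslant c$. By \eqref{equation:partials} again, $f_S$ is irreducible. So the last two conditions of (b) hold in both cases. Since $f_S\neq0$, we have $td\in\ZZ$, and \eqref{equation:congruence} gives $A-|w|\in\ZZ$.

Recall that $r$ is the denominator of $t$. Consider the variety
$$
\mathcal{C}=\{f(s^{rw_0}z_0,\ldots,s^{rw_{n+1}}z_{n+1})=0\}\subset\Aff^{n+2}\times\Aff^1.
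$$
Its fibre over $s=0$ is $C_S$. The substitution $x_i=s^{rw_i}z_i$ is a birational morphism $\mathcal{C}\to C\times\Aff^1$. Extend $v$ by
$$
\widetilde v\Big(\sum G_ks^k\Big)=\min_k\big(v(G_k)+k/r\big).
$$
Then $\widetilde v(z_i)=0$ for all $i$. So the centre of $\widetilde v$ on $\mathcal{C}$ is a cone $Z\subset C_S$ that dominates $B$ and lies in no coordinate hyperplane.

At the generic point of $Z$, the functions $s$ and $z_i$, $i\neq l$, are \'etale coordinates on $\mathcal{C}$, and our morphism has Jacobian $s^{r|w|}$. The log discrepancy of $\widetilde v$ for $(C\times\Aff^1,C\times0)$ is $A$. Hence its log discrepancy for $(\mathcal{C},C_S)$ is $A-|w|$. In particular, $A\geqslant|w|$.

Write $F=s^{r\mu}\widetilde F$ in $\CC[\mathcal{C}]$, where $F_0=\widetilde F|_{C_S}\neq0$. We claim that
\begin{equation}
\label{equation:adjunction}
v(F)-\mu=\widetilde v(\widetilde F)\leqslant\frac m{a_1}(A-|w|).
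\end{equation}
In case (b), the log discrepancy is zero, so $Z=C_S$ and $\widetilde v(\widetilde F)=0$. In case~(a), we have $\dim Z\geqslant n+1-c\geqslant2|S|+4$. Lemma~\ref{lemma:mult} gives $\mult_ZF_0\leqslant m/a_1$. By inversion of adjunction, the pair $(\mathcal{C},C_S+\frac{a_1}m\{\widetilde F=0\})$ is log canonical at the generic point of $Z$. This proves \eqref{equation:adjunction}.

It remains to bound $\mu$. The ring $\CC[\mathcal{C}]$ is bigraded by $\deg z_i=(a_i,w_i)$ and $\deg s=(0,-1/r)$, and $\widetilde F$ has bidegree $(m,\mu)$. Putting $s=1$, we represent $F$ by a polynomial of degree $m$ all of whose monomials have $w$-weight at least $\mu$. Choose $k$ with $w_k/a_k$ maximal. One of these monomials does not involve $x_k$, so $\mu\leqslant m\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}(ii)]
\emph{Condition $(*)$ implies superrigidity.} Suppose that $E$ is a maximal divisor of a mobile system $\M\subset|mH|$, and let $F$ be a general member. By Lemma~\ref{lemma:centre}, we have $n\geqslant3c+3$.

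If $w=0$, then $t=0$, so $v$ is the order of vanishing along an exceptional divisor over $C\setminus0$. By Lemma~\ref{lemma:mult}, the boundary $\frac\iota m\{F=0\}$ has multiplicity at most one along $B$. It is therefore canonical at the generic point of $B$, a contradiction.

Thus $w\neq0$. Then $|w|\geqslant1$, either because $t=0$ or because $\delta(t)>0$. Lemma~\ref{lemma:key} gives
$$
A-1<\iota v(F)/m\leqslant\iota\rho+A-|w|.
$$
So there are indices $i<j$ with $\iota w_k/a_k>|w|-1\geqslant0$ for $k=i,j$. Since $a_j\geqslant\iota$, we get $|w|-w_j<1$. In particular $0<w_i<1$, so $t\in T$. Moreover, $w_k=\{ta_k\}$ for $k\neq j$, and $w_j=\{ta_j\}+p$ for an integer $p\geqslant0$. Hence $|w|-1\geqslant\delta(t)+p$, and
$$
\frac{\iota\{ta_i\}}{a_i}>\delta(t),\qquad\frac{\iota\{ta_j\}}{a_j}\geqslant\frac{\iota w_j}{a_j}-p>\delta(t).
$$
This contradicts $(*)$.

\emph{Rigidity implies $(*)$.} Let $X$ be rigid. Then $\iota\leqslant a_1$ by part (i). Suppose that two indices $i<j$ violate $(*)$ at some $t\in T$. Then $\delta(t)<1$, and $E_t$ is a maximal divisor of the pencil spanned by $x_i^{a_j}$ and $x_j^{a_i}$. Take $E$ and $u$ from Lemma~\ref{lemma:link} for this pencil. By Lemma~\ref{lemma:centre}, we may apply Lemma~\ref{lemma:key} to $E$.

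Since $b(x_i),b(x_j)>0$ and $a_j\geqslant\iota$, we have $w_i>0$ and $w_j>A-1$. It follows that $A=|w|$, and that $b(x_k)\leqslant w_k<1$ for $k\neq j$. Also
$$
b(x_j)\leqslant w_j-(A-1)\leqslant1-w_i<1.
$$
As $b(u)=1$, the prime $u$ is not a coordinate. Lemma~\ref{lemma:key} now gives $v(u)/\deg u\leqslant\rho\leqslant w_k/a_k$ for some $k$. Therefore $b(x_k)/a_k\geqslant1/\deg u$, that is, $\deg'x_k\leqslant0$. This contradicts Lemma~\ref{lemma:link}.
\end{proof}

\section{Fano hypersurfaces of large index}
\label{section:index}

We now prove Theorem~\ref{theorem:growth}. The upper bound does not use rigidity.

\begin{lemma}
\label{lemma:upper}
The ambient space of a Fano hypersurface has terminal singularities, and $\iota<\sum a_i\leqslant2(s_n-1)^2$.
\end{lemma}

\begin{proof}
Regard $\delta$ as a function on $(0,1)$. It is right continuous and piecewise linear with slope $\iota>0$. It jumps down exactly at the points of $T$, where its value is positive. Since $\delta(1/d)=\iota/d$, it is positive on $[1/d,1)$. Hence $\sum\{ta_i\}>1$ whenever $t\in(0,1)$ and some $ta_i$ is an integer. By the Reid--Tai criterion, $\PP(a_0,\ldots,a_{n+1})$ is terminal.

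The primitive generators of the rays of its fan therefore span an $(n+1)$-dimensional lattice simplex with exactly one interior lattice point. The volume of this simplex is $\sum a_i/(n+1)!$. By \cite[Theorem~2.2]{AKN}, any such simplex has volume at most $2(s_n-1)^2/(n+1)!$ in our indexing.
\end{proof}

The examples that give the lower bound have weights too large for Lemma~\ref{lemma:centre}. We use double covers, for which a direct estimate replaces it.

\begin{lemma}
\label{lemma:double}
Let $\iota,q_1,\ldots,q_N$ be divisors of a positive integer $L$ such that
$$
q_i\geqslant4\iota,\qquad\gcd(q_1,\ldots,q_N)=1,\qquad L\mid q_1+\cdots+q_N.
$$
For $t\in\frac1L\ZZ\cap(0,1)$, consider the positive integer $\gamma(t)=\sum\{tq_i\}$. Suppose that whenever $\gamma(t)=1$, at most one index $i$ satisfies $\iota\{tq_i\}>q_i\{\iota t\}$. Let $n\geqslant N+2$ and $h=\sum q_i+(n-N)L$. Then the family
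$$
X_{2h}\subset\PP(\iota,q_1,\ldots,q_N,\underbrace{L,\ldots,L}_{n-N},h)
$$
has quasi-smooth members, and each of them is a superrigid Fano hypersurface of index $\iota$.
\end{lemma}

\begin{proof}
The Fermat member is quasi-smooth. We have $T=\frac1L\ZZ\cap(0,1)$ and $\delta(t)=\gamma(t)-1+\{\iota t\}$. If $\gamma(t)=1$, then at least two of the $\{tq_i\}$ are non-zero, so the hypothesis forces $\{\iota t\}>0$. Thus $\delta>0$ on $T$. The fixed locus of $t$ has codimension $\delta(t)+\delta(1-t)+2>2$. So a quasi-smooth member $X$ is well-formed and terminal. By hypothesis it satisfies $(*)$.

Write $f=y^2-g(x_0,\ldots,x_n)$. Suppose that $E$ is a maximal divisor of a mobile system in $|mH|$, with general member $F$. The norm $F(x,y)F(x,-y)$ is a polynomial in $x_0,\ldots,x_n$ of degree $2m$ that is not divisible by $x_0$. Its multiplicity is at most $2m/a_1$ at the origin, and hence at every point of $\Aff^{n+1}$. It follows that
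$$
\mult_pF\leqslant2m/a_1\leqslant m/(2\iota)\quad\text{for all }p\in C\setminus0.
$$
This is clear where $C\to\Aff^{n+1}$ is \'etale. At a ramification point, the norm has multiplicity $2\mult_pF$ on $C$, and pulling back to $C$ at most doubles multiplicities. Consequently $A\geqslant2\iota v(F)/m>2(A-1)$, so $A<2$.

By \eqref{equation:codim}, the number $t$ attached to $E$ is non-zero. Let $S'$ index the coordinates whose weights satisfy $ta_i\notin\ZZ$. As $td\in\ZZ$, these coordinates define a normal crossing divisor on $C$ near the generic point of $B$. Hence
$$
2>A\geqslant\sum_{i\in S'}w_i\geqslant1+\delta(t)>1.
$$
The three middle terms are congruent modulo $\ZZ$, so they are equal. Thus $v$ is a log canonical place of this divisor, and $B$ is a component of its stratum $C\cap\{x_i=0,\ i\in S'\}$.

The derivatives $\partial f/\partial x_i$ with $i\in S'$ vanish on the fixed subspace. So $f_{S'}$ has an isolated critical point on that subspace, which has dimension at least three. Therefore $f_{S'}$ is irreducible and $B$ is the whole stratum. It follows that $S=S'$, that $w_i=\{ta_i\}$ for all $i$, and that case (b) of Lemma~\ref{lemma:key} holds. Together with $(*)$, the lemma gives
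$$
\iota v(F)/m\leqslant\iota\rho\leqslant\delta(t)=A-1.
$$
So $E$ is not maximal, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:growth}]
The upper bound is Lemma~\ref{lemma:upper}. For the lower bound, put $k=n-8\geqslant2$ and
$$
\iota=s_k,\qquad q_1=s_{k+1},\qquad q_2=(\iota-1)q_1,\qquad q_3=s_{k+2}=\iota q_2+1.
$$
Modulo $\iota$, we have $q_1\equiv q_3\equiv1$ and $q_2\equiv-1$. Let
$$
L=(q_1+q_2+q_3)s_0\cdots s_{k+2},
$$
and let $q_4,\ldots,q_N$ be the numbers $L/s_0,\ldots,L/s_{k+2}$. Then $N=n-2$. Since $\sum_{i\leqslant k+2}1/s_i=1-1/(s_0\cdots s_{k+2})$, we have $\sum q_i=L$. All the $q_i$ divide $L$ and are at least $4\iota$, and $\gcd(q_1,q_3)=1$.

Suppose that $\gamma(t)=1$. Write $t=j/\iota+\epsilon$ with $j\in\ZZ$ and $0\leqslant\epsilon<1/\iota$. To apply Lemma~\ref{lemma:double}, it suffices to show that $\{tq_i\}\leqslant\epsilon q_i$ for all $i\geqslant2$. This is clear if $j=0$, so let $1\leqslant j\leqslant\iota-1$. If $\epsilon q_2<j/\iota$, then $\epsilon q_1<1/\iota$, and
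$$
\{tq_1\}+\{tq_2\}=\Big(\frac j\iota+\epsilon q_1\Big)+\Big(1-\frac j\iota+\epsilon q_2\Big)\geqslant1.
$$
Equality holds only if $\epsilon=0$, and then $\{tq_3\}>0$. Either way $\gamma(t)>1$, a contradiction. Hence $\epsilon q_2\geqslant j/\iota$, and $\{tq_2\}=\{\epsilon q_2-j/\iota\}\leqslant\epsilon q_2$. For $i\geqslant3$ we have $\epsilon q_i\geqslant\epsilon\iota q_2\geqslant1>\{tq_i\}$.

Lemma~\ref{lemma:double} now gives a superrigid Fano hypersurface of dimension $n$ and index $s_{n-8}$. The last assertion of the theorem follows from $2^{2^{k-1}}\leqslant s_k\leqslant2^{2^k}$.
\end{proof}

\end{document}
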